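# Uniqueness and non-uniqueness for the singular integration by parts formula of the $\Phi^4_3$ Euclidean QFT

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study whether the renormalized integration by parts formula, that is the Euclidean Dyson–Schwinger equation, determines the $\Phi^4_3$ measure. Among measures with the Hölder regularity of the free field, we prove that it does if the ultraviolet limit in the formula is attained at a suitable polynomial rate in the dual of an energy norm. This holds on the torus for all values of the parameters, and on $\mathbb R^3$ in the whole high temperature phase. No coupling with the free field is assumed. If the rate is dropped, the statement fails: the solutions are then dense, in total variation, among all probability measures that are absolutely continuous with respect to $\Phi^4_3$.

**A.M.S. subject classification:** 60H17, 81T08, 81S20, 28C20

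# Table of contents

1. Introduction
2. Formulation of the problem
3. Uniqueness of solutions
4. Existence of solutions
5. Non-uniqueness without a rate

Appendix A. Besov spaces of random fields  
Appendix B. Stochastic estimates  
Appendix C. Estimates for the difference of two solutions

# 1 Introduction

The axioms of Wightman and of Osterwalder and Schrader describe what a quantum field theory (QFT) is. The task of telling one theory from another falls to the equations of motion, or Dyson–Schwinger equations. For a scalar Euclidean field these amount to an integration by parts (IbP) formula for a probability measure on distributions. When the model needs renormalization, the formula contains an ultraviolet limit, and it is a basic question whether it still determines the measure.

Without renormalization this is the classical problem of recovering a measure from its logarithmic gradient. We refer to [Bog10], and to [BDV26] for a recent treatment on the line. The singular problem was formulated by De Vecchi, Gubinelli and Turra [DGT22]. They solved it for the exponential interaction on $\mathbb R^2$ with small charge, in a class of measures at finite Wasserstein distance from the free field.

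The main example beyond two dimensions is the $\Phi^4_3$ model. Gubinelli and Hofmanová [GH21] proved that it satisfies an IbP formula, in which the renormalized cube is only a distribution on the space of fields. To our knowledge, no uniqueness or non-uniqueness result for this formula was available. The classical theory does not apply, since the measure is singular with respect to its smooth translates [HP26]. Work on Dirichlet forms and operators, such as [ZZ18b, Nag26], takes the measure as given. There are also characterizations of $\Phi^4_3$ as the invariant measure of an already constructed dynamics, on the torus [HM18b, HS22] and on $\mathbb R^3$ at small coupling [DHYZ25]. They do not answer the question, because a solution of the IbP formula is not known to be related to that dynamics.

Let us state the problem. Fix $\lambda>0$ and $r\in\mathbb R$. Let $\Lambda$ be $\mathbb R^3$ or a torus $\mathbb T^3_\ell$ of side $\ell\in\mathbb N$, and put $A=1-\Delta$. Let $P_t$ be the kernel of $e^{-tA}$ on $\Lambda$, and let $\mathcal G_t=\int_t^\infty P_s\,ds$. Fix a smooth radial probability density $\rho$ supported in the unit ball, and write $u_\delta=S_\delta u=\delta^{-3}\rho(\cdot/\delta)*u$. For $0<\delta\le1$ define

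$$B_\delta(\varphi)=A\varphi+p_\delta(\varphi_\delta),\qquad p_\delta(u)=\lambda u^3+(r-3\lambda a_\delta+9\lambda^2b_\delta)u,$$

$$a_\delta=S_\delta^2\mathcal G_0(0),\qquad b_\delta=2\int_0^\infty\!\!\int_\Lambda (S_\delta P_t)(S_\delta\mathcal G_t)^2\,dx\,dt .$$

We call a probability measure $\nu$ on $\mathcal S'(\Lambda)$ *regular* if its Littlewood–Paley blocks satisfy the bounds of the free field:

$$\sup_{j,x}2^{-j(1/2+\kappa)}\|\Delta_j\varphi(x)\|_{L^p(\nu)}<\infty\qquad\text{for all }\kappa>0,\ p<\infty. \tag{1.1}$$

The direct analogue of the problem in [DGT22] is the following.

**Problem A.** *Find a regular $\nu$ such that, for all $F\in\mathrm{Cyl}^b$ and $f\in\mathcal S(\Lambda)$,*

$$\int D_fF\,d\nu=\lim_{\delta\to0}\int F\,\langle B_\delta,f\rangle\,d\nu .$$

We also consider a quantitative version. Write $|f|_k$ for the norm of $f$ in $W^{k,1}(\Lambda)$, and let $\theta>0$.

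**Problem A($\theta$).** *Find a regular $\nu$ for which there is a constant $C$ such that, for all $F\in\mathrm{Cyl}^b$, $f\in\mathcal S(\Lambda)$ and $\delta\in(0,1]$,*

$$\Big|\int\big(D_fF-F\langle B_\delta,f\rangle\big)d\nu\Big|\le C\delta^\theta\big(\|F\|_{L^2(\nu)}|f|_2+\|\nabla F\|_{L^2(\nu)}|f|_1\big). \tag{1.2}$$

Neither problem mentions a dynamics, a coupling or an expansion of the field. Let $\mu_\ell$ be the $\Phi^4_3$ measure on $\mathbb T_\ell^3$ with parameters $\lambda,r$ (see Section 2.3), and set

$$\theta_*=2-\sqrt3\approx0.268,\qquad \chi_\ell=\ell^{-3}\int\langle\varphi,1\rangle^2\,d\mu_\ell .$$

**Theorem 1.1.** *Let $\Lambda=\mathbb T^3_\ell$ and $\theta_*<\theta<1/2$. For all $\lambda>0$ and $r\in\mathbb R$, the measure $\mu_\ell$ is the unique solution to Problem A($\theta$).*

**Theorem 1.2.** *Let $\Lambda=\mathbb R^3$ and $\theta_*<\theta<1/2$.*

i. *The family $(\mu_\ell)$ is tight, and all its limit points as $\ell\to\infty$ solve Problem A($\theta$).*

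ii. *If $\liminf_\ell\chi_\ell<\infty$, then Problem A($\theta$) has exactly one solution. It is the limit of $\mu_\ell$, and it is invariant under all Euclidean motions.*

iii. *If $\limsup_\ell\ell^{-3}\chi_\ell>0$, then Problem A($\theta$) has more than one solution.*

Boundedness of the susceptibility $\chi_\ell$ is the usual definition of the high temperature phase, see [BD24]. The hypothesis of iii is long range order, which occurs at low temperature [FSS76].

The next result shows that the rate cannot simply be omitted.

**Theorem 1.3.** *Let $\Lambda$ be a torus or $\mathbb R^3$, and let $\mu$ solve Problem A($\theta$) for some $\theta>\theta_*$. Consider the measures $\nu=g\mu$, with $g$ bounded above and away from zero, for which*

$$\Big|\int\big(D_fF-F\langle B_\delta,f\rangle\big)d\nu\Big|\le o(1)\big(\|F\|_{L^2(\nu)}+\|\nabla F\|_{L^2(\nu)}\big)|f|_3\qquad(\delta\to0) \tag{1.3}$$

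*uniformly in $F$ and $f$. They solve Problem A, and they are dense in total variation among the probability measures that are absolutely continuous with respect to $\mu$.*

Since (1.3) extends to polynomial $F$, the moments of all these measures solve the same Dyson–Schwinger hierarchy.

**Remark 1.4.** The Wasserstein classes of [DGT22] do not restore uniqueness. Let $E\supset H^1$ be a Banach space such that $\mu_\ell$ has a coupling with the free field whose difference has integrable $E$-norm. By Section 4, $E=H^s$ with $s<1/2$ is an example. Reweighting this coupling by a bounded density $g$ couples $g\mu_\ell$ to a measure with bounded density with respect to the free field. By Talagrand's inequality [FÜ04], the latter measure is at finite $H^1$-Wasserstein distance from the free field. Hence $g\mu_\ell$ lies in the same class as $\mu_\ell$.

We now describe the proofs and the origin of their ingredients.

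Inequality (1.2) makes the gradient form of $\nu$ closable. The associated diffusion solves the stochastic quantization equation in a weak sense, close to the energy solutions of the KPZ equation [GJ14, GP18]. The main step is to show that such a solution, known at first only to have regularity $-1/2-\kappa$, is automatically paracontrolled in the sense of [GIP15, CC18]. We balance the rate $\delta^\theta$ against a tame estimate for the cube, choosing a different $\delta$ at each frequency. This is where $\theta_*$ appears.

The solution is then identified by a weak–strong argument based on the exponential transform of [HL15, JP23]. On $\mathbb R^3$ we conclude with the Holley–Stroock scheme, which was carried out for $\Phi^4_2$ in [BDW25]. We use the log-Sobolev inequality of [BD24] together with monotonicity.

Theorem 1.3 starts from the mechanism behind [HP26]: the variable $\langle B_\eta,h\rangle/(9\lambda^2b_\eta)$ tends to zero, while its derivative in the direction $f$ tends to $\langle f,h\rangle$. The directional derivatives of a density can therefore be cancelled by a small perturbation. We iterate this in the manner of convex integration [DS09].

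We do not know the optimal value of $\theta_*$, and Theorem 1.2 does not cover the critical point.

## Plan of the paper

Section 2 turns Problem A($\theta$) into a dynamical problem, expands the renormalized cube, and lists the known results that we use. Section 3 proves uniqueness and Section 4 existence. Theorem 1.3 is proved in Section 5. The appendices contain the analytic and stochastic estimates.

## Notation

$\mathrm{Cyl}^b$ consists of the functions $F(\varphi)=\tilde F(\langle\varphi,f_1\rangle,\dots,\langle\varphi,f_n\rangle)$, where $f_i\in\mathcal S(\Lambda)$ and $\tilde F$ is bounded together with all its derivatives. The $L^2(\Lambda)$-gradient is $\nabla F$, and $D_fF=\langle\nabla F,f\rangle$. We write $\|\cdot\|_p$ for the $L^p$ norm with respect to the probability measure in use. Functions on a torus are also viewed as periodic functions on $\mathbb R^3$.

We put $\langle x\rangle=(1+|x|^2)^{1/2}$, $S_0=\mathrm{id}$, $\mathcal L=\partial_t+A$ and $Iu(t)=\int_{-\infty}^te^{-(t-s)A}u(s)\,ds$. Bony's decomposition is $uv=u\prec v+u\circ v+v\prec u$, and $\mathrm{com}(u,v,w)=(u\prec v)\circ w-u\,(v\circ w)$.

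For a random distribution $u$ depending on time, set

$$\|u\|_{\alpha,p}=\sup_{j,t,x}2^{j\alpha}\|\Delta_ju(t,x)\|_p,\qquad [u]_{\alpha,p}=\sup_{s\ne t,\,x}\frac{\|u(t,x)-u(s,x)\|_p}{|t-s|^{\alpha/2}} .$$

The first norm defines the space $\mathcal C^\alpha_p$. We let $\mathcal C^{\alpha-}_{p-}$ be the intersection of the spaces $\mathcal C^{\alpha'}_{p'}$ over $\alpha'<\alpha$ and $1\le p'<p$, and $\mathcal C^{\alpha-}=\mathcal C^{\alpha-}_{\infty-}$. The deterministic Hölder–Besov spaces are denoted by $C^\alpha$.

The letter $\kappa$ stands for an arbitrarily small positive number. Implicit constants may depend on $\lambda$, $r$, $\rho$ and the exponents, but not on $\ell$ or on the cutoffs.

# 2 Formulation of the problem

## 2.1 Reformulation of Problem A($\theta$)

Given a space-time white noise $\xi$ on $\mathbb R\times\Lambda$, let $X=\sqrt2\,I\xi$. Its covariance is $\mathcal G_{|t-s|}(x-y)$.

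**Problem B($\theta$).** *Find a pair $(\varphi,\xi)$, stationary in time, such that the noise after any time $t$ is independent of $(\varphi,\xi)$ up to time $t$, and*

$$\varphi\in\mathcal C^{-1/2-},\qquad \|\varphi-X+Ip_\delta(\varphi_\delta)\|_{0,2}\le C\delta^\theta\quad\text{for }\delta\in(0,1]. \tag{2.1}$$

**Theorem 2.1.** *Every solution to Problem A($\theta$) is the law of $\varphi_0$ for some solution to Problem B($\theta$).*

We use two inequalities of Kipnis–Varadhan type [KV86]. Let $\varphi$ be a stationary reversible Markov process with generator $\mathfrak L$ and Dirichlet form $\mathcal E$. For $\tau>0$ let $\|g\|_{*,\tau}^2=\langle g,(\tau^{-1}-\mathfrak L)^{-1}g\rangle$. This norm is dual to $(\tau^{-1}\|F\|_2^2+\mathcal E(F,F))^{1/2}$. For an interval $J$ of length $\tau$,

$$\mathbb E\Big|\int_Jg_s(\varphi_s)ds\Big|^2\le3\int_J\|g_s\|_{*,\tau}^2ds,\qquad \tau\|g\|_{*,\tau}^2\lesssim\mathbb E\Big|\int_Jg(\varphi_s)ds\Big|^2. \tag{2.2}$$

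Both follow from the spectral theorem. Indeed, for $x\ge0$ the kernel $e^{-x|s-s'|}$ has norm at most $\min(\tau,2/x)$ on $L^2(J)$, and its integral over $J^2$ is comparable to $\tau/(\tau^{-1}+x)$.

**Proof of Theorem 2.1.** *Step 1.* Let $\mathcal E(F,G)=\int\langle\nabla F,\nabla G\rangle d\nu$ on $\mathrm{Cyl}^b$. Suppose that $F_n\to0$ and $\nabla F_n\to v$ in $L^2(\nu)$. Apply (1.2) to $GF_n$ with $G\in\mathrm{Cyl}^b$, let $n\to\infty$, and then let $\delta\to0$. We get $\int G\langle v,f\rangle d\nu=0$, so $v=0$. Thus $\mathcal E$ is well defined and closable, and (1.2) extends to the domain $\mathbb D$ of its closure.

*Step 2.* By (1.1), $\nu$ is carried by a weighted $H^{-1}$ space. A closed gradient form on a separable Hilbert space is quasi-regular and local [MR92, Sections IV.4 and V.1]. Since $\mathcal E(1,1)=0$, it is associated with a conservative diffusion $\varphi$, which we take stationary with marginal $\nu$ and indexed by $\mathbb R$. For $F\in\mathbb D$, the martingale part $M^F$ of $F(\varphi_t)$ is continuous, with bracket $2\int\|\nabla F(\varphi_s)\|_{L^2}^2ds$ [AR91].

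The functions $l_f=\langle\cdot,f\rangle$ belong to $\mathbb D$. By Lévy's theorem $M^{l_f}=\sqrt2\,W(f)$, where $W$ is a cylindrical Wiener process in the filtration of $\varphi$. Put $\xi=\partial_tW$.

Let $u^\delta=(1-\mathfrak L)^{-1}(l_f+\langle B_\delta,f\rangle)$. For $F\in\mathbb D$,

$$\int(u^\delta-l_f)F\,d\nu+\mathcal E(u^\delta-l_f,F)=\int\big(F\langle B_\delta,f\rangle-D_fF\big)d\nu .$$

Hence $u^\delta\to l_f$ in $\mathbb D$ by (1.2). Passing to the limit in Dynkin's formula for $u^\delta$ gives, in $L^2$,

$$\langle\varphi_t-\varphi_s,f\rangle+\lim_{\delta\to0}\int_s^t\langle B_\delta(\varphi_{s'}),f\rangle ds'=\sqrt2\,(W_t-W_s)(f). \tag{2.3}$$

*Step 3.* Let $f_s$ be the kernel of $e^{-(t-s)A}\Delta_j$ centered at $x$, so that $|f_s|_k\lesssim2^{kj}e^{-c4^j(t-s)}$. For $\delta'\le\delta$, (1.2) gives

$$\|\langle B_\delta-B_{\delta'},f_s\rangle\|_{*,4^{-j}}\lesssim\delta^\theta2^je^{-c4^j(t-s)} .$$

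Divide $(-\infty,t]$ into intervals of length $4^{-j}$ and apply (2.2) on each. Summing, we obtain

$$\|Ip_\delta(\varphi_\delta)-Ip_{\delta'}(\varphi_{\delta'})\|_{0,2}\lesssim\delta^\theta .$$

Let $u=\varphi-X+\lim_\delta Ip_\delta(\varphi_\delta)$. By (2.3), $\mathcal Lu=0$, so $u_t=e^{-(t-s)A}u_s$. Since $u\in\mathcal C^{-1}_2$, letting $s\to-\infty$ shows that $u=0$. This proves (2.1). □

## 2.2 A priori deductions for the quartic interaction

We use two cutoffs: $\varepsilon$ smooths the noise, and $\delta$ smooths the field inside the cube. For $\varepsilon,\delta\in[0,1]$, not both zero, define

$$X^{\varepsilon,\delta}=S_\delta X_\varepsilon,\qquad Q^{\varepsilon,\delta}={:}(X^{\varepsilon,\delta})^2{:},\qquad T^{\varepsilon,\delta}=S_\delta I({:}X_\varepsilon^3{:}),\qquad H^{\varepsilon,\delta}=S_\delta I({:}X_\varepsilon^2{:}).$$

We drop the index $(\varepsilon,\delta)$ when it is fixed by the context. Put $a=\mathbb E[X^2]$, $b=\mathbb E[QH]$ and

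$$\Theta_1=X\circ T,\qquad\Theta_2=Q\circ H-b,\qquad\Theta_3=Q\circ T-3bX,$$

$$p_{\varepsilon,\delta}(u)=\lambda u^3+(r-3\lambda a+9\lambda^2b)u .$$

Note that $p_{0,\delta}=p_\delta$. To the objects $\Xi=X,Q,T,H,\Theta_1,\Theta_2,\Theta_3$ we assign the degrees $|\Xi|=-\frac12,-1,\frac12,1,0,0,-\frac12$. The following is proved in Appendix B.

**Proposition 2.2.** *Let $0\le\theta<1/2$ and $p<\infty$.*

i. *Each $\Xi^{\varepsilon,\delta}$ is bounded in $\mathcal C^{|\Xi|-}$ and has a limit $\Xi^{0,0}$, with $\|\Xi^{\varepsilon,\delta}-\Xi^{0,0}\|_{|\Xi|-\theta-\kappa,p}\lesssim(\varepsilon+\delta)^\theta$. The bound for $T$ also holds with $I({:}(X^{\varepsilon,\delta})^3{:})$ in place of $T^{\varepsilon,\delta}$.*

ii. *For the index $(\varepsilon,0)$ we have $[T]_{1/2,p}\lesssim1$. If $\varepsilon>0$, then $\||\nabla H|^2-b\|_{-\kappa,p}\lesssim1$ and $\|Q\|_{\gamma-1,p}\lesssim\varepsilon^{-\gamma-\kappa}$ for $\gamma\ge0$.*

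iii. *For $\delta'\le\delta$ and $\tau>0$, $\ \|\int_0^\tau\langle{:}X_\delta^3{:}-{:}X_{\delta'}^3{:},f\rangle ds\|_2\lesssim\tau^{1/2}\delta^\theta|f|_1$.*

iv. *We have $b_\delta\simeq\log(e/\delta)$ and $\|\langle{:}X_\delta^3{:},f\rangle\|_p\lesssim b_\delta^{1/2}\|f\|_{L^2}$. The values of $a$ and $b$ on $\mathbb T_\ell^3$ and on $\mathbb R^3$ differ by $O(e^{-\ell/2})$.*

Fix an index. To a random field $Z$ we associate

$$Y=Z+\lambda T,\qquad U=Y+3\lambda Z\prec H,\qquad V=2Z\prec Y+Z\circ Z .$$

Then $Z^2=V-2\lambda Z\prec T$. Expand the cube, and substitute $Z=U-\lambda T-3\lambda Z\prec H$ in $Q\circ Z$. The terms containing $b$ cancel, and we find

$$p_{\varepsilon,\delta}(X+Z)=\lambda\,{:}X^3{:}+R,\qquad R=3\lambda Z\prec Q+R^\sharp, \tag{2.4}$$

where

$$\begin{aligned}R^\sharp={}&\lambda Z^3+r(X+Z)\\&+3\lambda\big[Q\prec Z+Q\circ U-\lambda\Theta_3-3\lambda Z\Theta_2-3\lambda\,\mathrm{com}(Z,H,Q)\big]\\&+3\lambda\big[Z^2\prec X+X\prec Z^2+X\circ V-2\lambda Z\Theta_1-2\lambda\,\mathrm{com}(Z,T,X)\big].\end{aligned} \tag{2.5}$$

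For the index $(0,0)$, these formulas define $R^\sharp$ and $R$. When $\delta=0$ we have $H=IQ$, and therefore

$$U=Y^\sharp+3\lambda\big(Z\prec IQ-I(Z\prec Q)\big),\qquad Y^\sharp:=Y+3\lambda I(Z\prec Q). \tag{2.6}$$

The point of the next lemma is that the bound in i is linear in the strong norm.

**Lemma 2.3.**

i. *Let $Z$ range over a bounded subset of $\mathcal C^{-1/2-}$. For $0<\gamma<1/2$ and $1\le q<p<\infty$,*

$$\|Z\|_{1/2-\kappa,p}+\|R^\sharp\|_{-1/2-\kappa,q}+\|R\|_{-1-\kappa,q}\lesssim1+\|U\|_{1+\gamma,p}.$$

ii. *Give $Z$ and $U$ the degrees $1/2$ and $3/2$, and let each of $Z$, $U$, $\Xi$ be bounded in $\mathcal C^{\deg-}$. Then $R^\sharp\in\mathcal C^{-1/2-}$ is a bounded and continuous function of these data. If two such sets of data differ by $O(\eta)$ in $\mathcal C^{(\deg-\theta)-}$, where $\theta<1/2$, then the corresponding $R$ differ by $O(\eta)$ in every $\mathcal C^{-3/2}_p$.*

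**Proof.** We use the estimates of Appendix A. Let $M=1+\|U\|_{1+\gamma,p}$ and $q<p'<p$. The field $Z-U=-\lambda T-3\lambda Z\prec H$ is bounded in $\mathcal C^{1/2-}$. This gives the bound on $Z$, and it shows that $U$ is bounded in $\mathcal C^{-1/2-}$.

Interpolate the two bounds on $U$ with weights $1/3$ and $2/3$. The resulting regularity is almost $\gamma/3>0$, so

$$\sup_{t,x}\|Z(t,x)\|_{3p'}\lesssim M^{1/3}.$$

This controls $Z^3$, $Z^2\prec X$ and $X\prec Z^2$. Next write

$$V=2Z\prec U-6\lambda Z\prec(Z\prec H)+(Z-U)\circ(Z-U)+(2Z-U)\circ U .$$

In the first and last terms we estimate the left factor in $\mathcal C^{-1/2-}$. In the second we use the pointwise bound twice. Thus $\|V\|_{(1+\gamma)/2,p'}\lesssim M$, which controls $X\circ V$. The remaining terms of (2.4)–(2.5) are at most linear in $(Z,U)$. This proves i.

For ii, note that $Y=U-3\lambda Z\prec H$ and $V$ lie in $\mathcal C^{1-}$. The formulas are built from bounded multilinear operations. In every product, resonant product and commutator that occurs, the sum of the regularities is at least $1/2-\kappa$. One argument may therefore lose $\theta<1/2$ derivatives. The roughest resulting term is $Z\prec Q$, of regularity $-1-\theta-\kappa>-3/2$. □

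Now let $Z$ be given with index $(\varepsilon,0)$. Since $S_\delta(X^{\varepsilon,0}+Z)=X^{\varepsilon,\delta}+Z_\delta$, we consider $Z_\delta$ with index $(\varepsilon,\delta)$. We denote the associated fields by $U^\delta$, $R^\delta$ and $R^{\sharp,\delta}$.

**Lemma 2.4.** *For $0<|\alpha|<1$, $\gamma>0$ and $q<p$,*

$$\|U^\delta-S_\delta U\|_{1+\gamma,q}\lesssim\delta^{\alpha-\gamma-\kappa}\|Z\|_{\alpha,p}. \tag{2.7}$$

*If $(Z,U)$ is bounded in $\mathcal C^{1/2-}\times\mathcal C^{3/2-}$ and $\varepsilon\le\delta$, then for all $\theta<1/2$ and $p<\infty$,*

$$\|R^\delta-R\|_{-3/2,p}\lesssim\delta^\theta. \tag{2.8}$$

**Proof.** We have $U^\delta-S_\delta U=3\lambda\Gamma$, where $\Gamma=Z_\delta\prec H_\delta-S_\delta(Z\prec H)$. If $\alpha<0$, each of the two terms satisfies (2.7) by (A.1) and (A.4). If $\alpha>0$, we write, as in [CET94],

$$\Gamma=(Z_\delta-Z)\prec H_\delta+\int\rho(y)\,\big(Z-Z(\cdot-\delta y)\big)\prec H(\cdot-\delta y)\,dy .$$

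Hence $\|\Gamma\|_{1-\kappa,q}\lesssim\delta^\alpha\|Z\|_{\alpha,p}$. Also $\|\Gamma\|_{n+1-\kappa,q}\lesssim\delta^{-n}\|Z\|_{\alpha,p}$ for every $n$. Interpolation with $n$ large gives (2.7).

By (2.7), (A.4) and Proposition 2.2, the data of indices $(\varepsilon,\delta)$ and $(\varepsilon,0)$ satisfy the hypothesis of Lemma 2.3 ii with $\eta=\delta^\theta$. This gives (2.8). □

## 2.3 A description of the $\Phi^4_3$ measure

On $\mathbb T^3_\ell$ consider, for $\varepsilon>0$, the equation

$$\mathcal L\psi=-p_{\varepsilon,0}(\psi)+\sqrt2\,\xi_\varepsilon. \tag{2.9}$$

The next theorem collects the results on $\Phi^4_3$ that we take from the literature.

**Theorem 2.5.**

i. *If the initial data converge to $\psi_0$ in $C^{-3/5}$ as $\varepsilon\to0$, then the solutions of (2.9) at any time $t>0$ converge in probability in $C^{-3/5}$. The limit $\Phi_t(\psi_0)$ depends only on $\psi_0$ and the noise, and it defines a Markov process* [Hai14, CC18, MW17].

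ii. *This process has a unique invariant probability measure $\mu_\ell$* [HM18b, HS22]. *The lattice $\Phi^4$ measures converge to $\mu_\ell$, together with their moments, and their stationary Langevin dynamics converge in law to the stationary process. In particular the latter is reversible* [HM18a, ZZ18a, GH21].

iii. *Every solution of (2.9) on $[s,\infty)$ satisfies $\|(\psi-X_\varepsilon)(t,x)\|_p\le C_p$ for $t\ge s+1$, uniformly in $\varepsilon$, $\ell$ and the initial datum* [MW20]; *see also* [DHYZ25].

iv. *The lattice measures satisfy a log-Sobolev inequality whose constant depends only on $\lambda$, $r$ and an upper bound for their susceptibility* [BD24, Theorem 1.1].

The lattice counterterm in [BD24] is the analogue of $-3\lambda a+9\lambda^2b$, because $2\int_0^\infty P_t\mathcal G_t^2\,dt=\frac23\mathcal G_0^3$. We record three consequences.

First, $\mu_\ell$ is even and translation invariant, by uniqueness. Second, $\Phi_t$ preserves the order of initial data in $C^{-1/2-\kappa}$, by i and the comparison principle for (2.9).

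Third, if $\chi_\ell\le\bar\chi$, there is $c=c(\lambda,r,\bar\chi)>0$ such that, for $\psi_0$ independent of the noise,

$$\mathrm{Ent}\big(\mathrm{Law}\,\Phi_t(\psi_0)\,|\,\mu_\ell\big)\le e^{-ct}\,\mathrm{Ent}\big(\mathrm{Law}\,\psi_0\,|\,\mu_\ell\big). \tag{2.10}$$

On the lattice this is iv. For bounded continuous initial densities it passes to the limit by ii and the joint lower semicontinuity of relative entropy. General densities follow by approximation.

# 3 Uniqueness of solutions

## 3.1 Proof of uniqueness for Problem A($\theta$)

Throughout this section $\theta_*<\theta<1/2$. For a noise $\xi$ on $\mathbb R\times\mathbb R^3$, let $\xi^\ell$ be the periodic extension of its restriction to $\mathbb R\times[-\ell/2,\ell/2)^3$. Let $X^\ell$ and $\Phi^\ell$ be the corresponding objects on $\mathbb T^3_\ell$.

**Proposition 3.1.** *Let $(\varphi,\xi)$ solve Problem B($\theta$).*

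i. *If $\Lambda$ is a torus, then $\varphi_t=\Phi_t(\varphi_0)$ almost surely for every $t>0$.*

ii. *If $\Lambda=\mathbb R^3$, there are distributions $\varphi_0^\ell$ on $\mathbb T^3_\ell$, determined by $(\varphi,\xi)$ up to time zero, with the following properties as $\ell\to\infty$. We have $\mathbb P(\|\varphi_0^\ell-X_0^\ell\|_{L^\infty}\le\ell)\to1$. For $t=\ell^{1/2}$ and $f\in C_c^\infty(\mathbb R^3)$, we have $\langle\Phi^\ell_t(\varphi^\ell_0)-\varphi_t,f\rangle\to0$ in probability.*

**Proposition 3.2.** *On $\mathbb T^3_\ell$ the free field $X^\ell_0$ can be coupled with a field $\psi^+$ so that, as $\ell\to\infty$,*

$$\mathbb P(\psi^+\ge X_0^\ell+\ell)\to1,\qquad\mathrm{Ent}(\mathrm{Law}\,\psi^+\,|\,\mu_\ell)\le\ell^C .$$

These are proved in Section 3.3 and Appendix C respectively. They imply uniqueness.

**Theorem 3.3.** *Let $\nu$ solve Problem A($\theta$). On $\mathbb T^3_\ell$ we have $\nu=\mu_\ell$. On $\mathbb R^3$ there is at most one such $\nu$ if $\liminf_\ell\chi_\ell<\infty$.*

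**Proof.** Let $(\varphi,\xi)$ be given by Theorem 2.1. On the torus, Proposition 3.1 i shows that $\nu$ is invariant for $\Phi$, so $\nu=\mu_\ell$.

On $\mathbb R^3$, let $\ell\to\infty$ along a fixed sequence on which $\chi_\ell$ is bounded, and put $t=\ell^{1/2}$. Let $F$ be a bounded, Lipschitz, increasing function of finitely many variables $\langle\varphi,f_i\rangle$, with $0\le f_i\in C_c^\infty$. Sample $\psi^+$ given $X^\ell_0$, using independent randomness. With probability tending to one we have $\varphi_0^\ell\le\psi^+$, and hence $\Phi^\ell_t(\varphi_0^\ell)\le\Phi^\ell_t(\psi^+)$. Therefore

$$\int F\,d\nu=\mathbb EF(\varphi_t)\le\mathbb EF(\Phi^\ell_t(\psi^+))+o(1)=\int F\,d\mu_\ell+o(1).$$

The last step uses (2.10), Pinsker's inequality and $e^{-ct}\ell^C\to0$.

Applying this to $(-\varphi,-\xi)$ and $-F(-\,\cdot)$ gives the opposite inequality. Thus $\int F\,d\nu=\lim\int F\,d\mu_\ell$, and such functions $F$ determine $\nu$. □

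## 3.2 Regularity of solutions to Problem B($\theta$)

**Theorem 3.4.** *Let $(\varphi,\xi)$ solve Problem B($\theta$), and consider $Z=\varphi-X$ with index $(0,0)$. Then*

$$Z\in\mathcal C^{1/2-},\qquad[Z]_{1/2-\kappa,p}<\infty\ \text{ for all }p,\qquad U\in\mathcal C^{3/2-},\qquad Y=-IR .$$

*The bounds depend on the solution only through those in (2.1).*

**Proof.** By (2.1), (2.4) and Proposition 2.2 i,

$$\|Y+IR^\delta\|_{0,2}+\|Y^\sharp+IR^{\sharp,\delta}\|_{0,2}\lesssim\delta^\theta. \tag{3.1}$$

For the second term we also used $\|Z\prec Q-Z_\delta\prec Q^{0,\delta}\|_{-2,2}\lesssim\delta^\theta$, which needs only $Z\in\mathcal C^{-1/2-}$.

*Step 1: $Y\in\mathcal C^{1-}_{2-}$.* Suppose that $Y\in\mathcal C^{\beta-}_{2-}$ with $-1/2\le\beta\le1$. This is true for $\beta=-1/2$. Then $Z\in\mathcal C^{(\beta\wedge1/2)-}_{2-}$ and $U\in\mathcal C^{\beta-}_{2-}$. By (A.4) and (2.7), $\|U^\delta\|_{1+\gamma,p}\lesssim\delta^{\beta-1-\gamma-\kappa}$ for $p<2$ and $\gamma>0$. Lemma 2.3 i with small $\gamma$ gives, for all $q<2$,

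$$\|R^{\sharp,\delta}\|_{-1/2-\kappa,q}+\|R^\delta\|_{-1-\kappa,q}\lesssim\delta^{\beta-1-\kappa}. \tag{3.2}$$

Moreover $Z_\delta\prec Q^{0,\delta}$ is bounded in $\mathcal C_q^{(\beta\wedge0)-1-\kappa}$. From (3.1) and the Schauder estimate (A.5),

$$\|\Delta_jY(t,x)\|_q\lesssim\delta^\theta+2^{-j(1+(\beta\wedge0)-\kappa)}+2^{-j(3/2-\kappa)}\delta^{\beta-1-\kappa}.$$

For $j\ge0$ choose $\delta$ so that $\delta^{1+\theta-\beta}=2^{-3j/2}$. Then $Y\in\mathcal C^{\beta'-}_{2-}$, where

$$\beta'=\min\Big(1+(\beta\wedge0),\ \frac{3\theta}{2(1+\theta-\beta)}\Big).$$

Now

$$\tfrac32\theta-\beta(1+\theta-\beta)\ge\tfrac32\theta-\tfrac14(1+\theta)^2>0,$$

where the last inequality is the condition $\theta>2-\sqrt3$. So $\beta'\ge\min(1,\beta+c)$ for a fixed $c>0$, and finitely many iterations reach $\beta=1$.

*Step 2: $U\in\mathcal C^{3/2-}_{2-}$.* The right side of (3.2) is now $\delta^{-\kappa}$. Taking $\delta^\theta=4^{-j}$ in (3.1) shows that $Y^\sharp\in\mathcal C^{3/2-}_{2-}$. Taking $\delta^\theta=|t-s|\le1$ and using (A.5) shows that

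$$\|\Delta_j(Y_t-Y_s)(x)\|_q\lesssim\min\big(|t-s|^{1/2-\kappa},2^{-j/2}\big).$$

Summing over $j$ and using Proposition 2.2 ii, we obtain $[Z]_{1/2-\kappa,q}<\infty$ for $q<2$. The claim follows from (2.6) and (A.6).

*Step 3: higher moments.* Suppose that $U\in\mathcal C^{3/2-}_{p-}$ with $p\ge2$, and let $q<4p/3$. Since also $U\in\mathcal C^{-1/2-}$, interpolation gives $U\in\mathcal C_q^{1+\gamma}$ for some $\gamma\in(0,1/2)$. Hence $Z\in\mathcal C^{1/2-}_{q-}$.

By (2.7), $U^\delta$ is bounded in $\mathcal C^{1+\gamma}_{q'}$ for $q'<q$. By Lemma 2.3 i, $R^{\sharp,\delta}$ and $R^\delta$ are bounded in $\mathcal C^{-1/2-}_{q-}$ and $\mathcal C^{-1-}_{q-}$ respectively. Then (3.1), (A.5) and Fatou's lemma give $Y^\sharp\in\mathcal C^{3/2-}_{q-}$ and $[Z]_{1/2-\kappa,q'}<\infty$. Thus $U\in\mathcal C^{3/2-}_{q-}$, again by (2.6) and (A.6).

Iterating, we obtain all moments. Finally, (2.8) and (3.1) give $Y=-IR$. □

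## 3.3 Proof of Proposition 3.1

*Step 1: smooth approximate solutions.* Let $Z$, $U$ and $R^\sharp$ be as in Theorem 3.4. For $\varepsilon>0$ define

$$\tilde Y=-I\big(3\lambda Z\prec Q^{\varepsilon,0}+S_\varepsilon R^\sharp\big),\qquad\tilde Z=\tilde Y-\lambda T^{\varepsilon,0},\qquad\tilde\varphi=X_\varepsilon+\tilde Z .$$

These fields are adapted and smooth in space. Let $\tilde U$ and $\tilde R^\sharp$ be associated with $\tilde Z$ and the index $(\varepsilon,0)$.

By Proposition 2.2 i, $\tilde Y\to Y$ in $\mathcal C^{1-}$ and $\tilde Z\to Z$ in $\mathcal C^{1/2-}$, and $\sup_{t,x}\|(\tilde Z-Z)(t,x)\|_p\lesssim\varepsilon^{1/2-\kappa}$. Together with Proposition 2.2 ii, this shows that

$$(\tilde Z-Z)\prec Q^{\varepsilon,0}\to0\ \text{ in }\mathcal C^{-1/2-},\qquad(\tilde Z-Z)\prec H^{\varepsilon,0}\to0\ \text{ in }\mathcal C^{3/2-}.$$

We have

$$\tilde U=-IS_\varepsilon R^\sharp+3\lambda\big(Z\prec IQ^{\varepsilon,0}-I(Z\prec Q^{\varepsilon,0})\big)+3\lambda(\tilde Z-Z)\prec H^{\varepsilon,0}.$$

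By (A.6) and (2.6), $\tilde U\to U$ in $\mathcal C^{3/2-}$. By Lemma 2.3 ii, $\tilde R^\sharp\to R^\sharp$ in $\mathcal C^{-1/2-}$. Hence (2.4) gives

$$\mathcal L\tilde\varphi=-p_{\varepsilon,0}(\tilde\varphi)+\sqrt2\,\xi_\varepsilon+E, \tag{3.3}$$

where $E=3\lambda(\tilde Z-Z)\prec Q^{\varepsilon,0}+\tilde R^\sharp-S_\varepsilon R^\sharp$ tends to zero in $\mathcal C^{-1/2-}$.

*Step 2: stability.* Let $\mathsf B_L$ be the ball of radius $L$ centered at the origin, and let $t\le2L^{1/2}$. Let $\psi$ solve

$$\mathcal L\psi=-p_{\varepsilon,0}(\psi)-d\psi+\sqrt2\,\xi_\varepsilon\ \text{ on }[0,t]\times\mathsf B_{L+2},\qquad\psi_0=\tilde\varphi_0\ \text{ on }\mathsf B_{L+2}, \tag{3.4}$$

for a constant $|d|\le e^{-L}$. Apply Lemma C.1. By (C.1) and Markov's inequality, the exponent in that lemma exceeds $L^{3/4}$ with probability $O(L^{-1/8})$. For fixed $L$, the term containing $E$ tends to zero in probability, by (A.7). Thus, for large $L$,

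$$\limsup_{\varepsilon\to0}\mathbb P\Big(\int_{\mathsf B_L}e^{-\langle x\rangle}(\psi_t-\tilde\varphi_t)^2dx>e^{-L/4}\Big)\lesssim L^{-1/8}. \tag{3.5}$$

*Step 3: proof of i.* Let $\psi$ solve (2.9) with $\psi_0=\tilde\varphi_0$, and view it as a periodic function on $\mathbb R^3$. As $\varepsilon\to0$, we have $\tilde\varphi_t\to\varphi_t$, and $\psi_t\to\Phi_t(\varphi_0)$ by Theorem 2.5 i. Letting $L\to\infty$ in (3.5) proves the claim.

*Step 4: proof of ii.* Let $L=\ell/4$ with $\ell$ large, and let $\zeta=\zeta_{L+2}$ be the cutoff from Appendix C. Define

$$\varphi_0^\ell=X_0^\ell+\zeta\,(\varphi_0-X_0^\ell)$$

on the fundamental cell, and extend it periodically. On $\mathsf B_{L+3}$, the Gaussian field $X_0-X_0^\ell$ and its derivatives have bounded variances, since $\xi=\xi^\ell$ on the cell. As $Z\in\mathcal C^{1/2-}$, the first assertion follows from (A.7).

Let $\psi$ solve (2.9) on $\mathbb T^3_\ell$ with noise $\xi^\ell$ and initial datum $S_\varepsilon X_0^\ell+\zeta(\tilde\varphi_0-S_\varepsilon X_0^\ell)$. By Proposition 2.2 iv, $\psi$ satisfies (3.4), with $d$ the difference of the counterterms. Since $\psi_t\to\Phi_t^\ell(\varphi_0^\ell)$, the second assertion follows from (3.5). □

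# 4 Existence of solutions

In this section $\theta_*<\theta<1/2$, and all bounds are uniform in $\ell$.

## 4.1 The approximating problem

By Theorem 2.5 iii and the Krylov–Bogoliubov argument, (2.9) has an adapted solution $\psi^\varepsilon$ that is jointly stationary with $\xi$. Consider $Z=\psi^\varepsilon-X_\varepsilon$ with index $(\varepsilon,0)$. It is bounded in every $L^p$, and $Y=-IR$.

**Lemma 4.1.** *The quantities $\|Z\|_{1/2-\kappa,p}$, $[Z]_{1/2-\kappa,p}$ and $\|U\|_{3/2-\kappa,p}$ are bounded uniformly in $\varepsilon$.*

**Proof.** Let $p\ge2$ and $M=1+\|U\|_{5/4,p}$. This is finite, because for $\varepsilon>0$ the field $R$ has pointwise moments of all orders and $H$ is smooth. By Lemma 2.3 i, (A.5), (A.6) and (2.6), the three quantities with $q<p$ in place of $p$ are $\lesssim M$.

Take $q>9p/10$, and interpolate between $\mathcal C^{3/2-\kappa}_q$ and $\mathcal C^{-1/2-}$ with weights $9/10$ and $1/10$. We get $M\lesssim1+M^{9/10}$, so $M\lesssim1$. □

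By Lemma 4.1 and (2.8), for $\varepsilon\le\delta$ the field

$$Z+Ip_{\varepsilon,\delta}(S_\delta\psi^\varepsilon)=\lambda\big(I({:}(X^{\varepsilon,\delta})^3{:})-T^{\varepsilon,0}\big)+I(R^\delta-R)$$

is $O(\delta^\theta)$ in $\mathcal C^0_2$. By Kolmogorov's criterion, the laws of $Z$ are tight in $C(\mathbb R\times\mathbb T^3_\ell)$. Hence $(\psi^\varepsilon,\xi)$ converges in law along a subsequence to a pair $(\psi,\xi)$.

For fixed $\delta$, the blocks of the left side converge in law. By Fatou's lemma, $(\psi,\xi)$ solves Problem B($\theta$), with constants independent of $\ell$. By Proposition 3.1 i and Theorem 2.5 ii, $\psi$ is the stationary Markov process. In particular it is reversible, with marginal $\mu_\ell$.

## 4.2 The integration by parts formula on the torus

Let $\mathcal P_t$ and $\mathcal E$ be the semigroup and the Dirichlet form of $\psi$ on $L^2(\mu_\ell)$. For $\delta'\le\delta$ put $g=\langle B_\delta-B_{\delta'},f\rangle$. By Theorem 3.4, (2.4), (2.8) and Proposition 2.2 iii,

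$$\Big\|\int_0^\tau g(\psi_s)\,ds\Big\|_2\lesssim\delta^\theta\big(\tau^{1/2}|f|_1+\tau|f|_2\big). \tag{4.1}$$

Use the second inequality in (2.2), with $\tau^{1/2}=|f|_1/|f|_2$. For every $G$ in the domain of $\mathcal E$ it gives

$$\Big|\int G\,\langle B_\delta-B_{\delta'},f\rangle\,d\mu_\ell\Big|\lesssim\delta^\theta\big(\|G\|_2|f|_2+\mathcal E(G,G)^{1/2}|f|_1\big). \tag{4.2}$$

By (2.1), $\psi$ satisfies (2.3). Let $N_t(f)=\lim_\delta\int_0^t\langle B_\delta(\psi_s),f\rangle ds$. Since $\delta$ is arbitrary in (4.1), we have $\|N_t(f)\|_2=o(t^{1/2})$ as $t\to0$. By Taylor's formula, for $F\in\mathrm{Cyl}^b$,

$$F(\psi_t)-F(\psi_0)=\sqrt2\,(W_t-W_0)(\nabla F(\psi_0))+o(t^{1/2})\quad\text{in }L^2 .$$

Hence $F$ lies in the domain of $\mathcal E$, and $\mathcal E(F,F)=\|\nabla F\|_2^2$. By reversibility,

$$\mathbb E[F(\psi_0)N_t(f)]=\tfrac12\mathbb E\big[(F(\psi_t)-F(\psi_0))\langle\psi_t-\psi_0,f\rangle\big]=t\int D_fF\,d\mu_\ell+o(t).$$

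The left side equals $t\lim_{\delta'}\int F_t\langle B_{\delta'},f\rangle d\mu_\ell$, where $F_t=t^{-1}\int_0^t\mathcal P_sF\,ds$. We have $\|F_t\|_2\le\|F\|_2$ and $\mathcal E(F_t,F_t)\le\mathcal E(F,F)$. Apply (4.2) to $G=F_t$, let $\delta'\to0$, and then let $t\to0$.

This proves (1.2) for $\mu_\ell$, with $C$ independent of $\ell$. Together with Theorem 3.3, it proves **Theorem 1.1**. □

## 4.3 Limit as $\ell\to\infty$

**Proof of Theorem 1.2.** The measures $\mu_\ell$ satisfy (1.1) uniformly. They are therefore tight in a weighted $H^{-1}(\mathbb R^3)$ space, with bounded moments. Take $f$ and the test functions in $F$ compactly supported. For fixed $\delta$, inequality (1.2) passes to any limit point, by Proposition 2.2 iv. It extends to Schwartz functions by density, and (1.1) passes to the limit as well. This proves i.

Point ii follows from i and Theorem 3.3, since the set of solutions is invariant under Euclidean motions.

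For iii, let $\mu$ be a limit point along a sequence with $\chi_\ell\ge c\ell^3$. It is even and translation invariant. Let $f_n=n^{-3}\rho(\cdot/n)$. Averaging over translations of the torus and using Jensen's inequality gives $\int\langle\varphi,f_n\rangle^2d\mu\ge c$. By the mean ergodic theorem, $\langle\varphi,f_n\rangle$ converges in $L^2(\mu)$ to a variable $m$, which is symmetric and not identically zero.

Apply (1.2) for $\mu$ to $F\cdot(1+\tanh\langle\varphi,f_n\rangle)$. Since $\|f_n\|_{L^2}\to0$, we obtain (1.2) for the regular probability measure $(1+\tanh m)\mu$, which differs from $\mu$. □

# 5 Non-uniqueness without a rate

Let $\mu$ be as in Theorem 1.3. We may assume $\theta<1/2$. By Theorems 2.1 and 3.4, $\mu$ is the law of $X_0+Z_0$ with $(Z,U)\in\mathcal C^{1/2-}\times\mathcal C^{3/2-}$. For all $p<\infty$ this gives

$$\|\langle B_\delta,f\rangle\|_p\lesssim b_\delta^{1/2}|f|_3,\qquad\|\langle\varphi_\delta^2-a_\delta,f\rangle\|_p\lesssim|f|_2. \tag{5.1}$$

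The first bound follows from (2.4), (2.8) and Proposition 2.2 iv. For the second, expand the square and use, with index $(0,\delta)$, the identity

$$XZ=Z\prec X+X\prec Z+X\circ Y-\lambda\Theta_1. \tag{5.2}$$

Let $\mathbb D$ be the Sobolev space of $\mu$ from Section 2.1. Let $\mathcal A\subset\mathbb D$ consist of the bounded functions with bounded gradient. For a function $g$ and an $L^2(\Lambda)$-valued function $\mathcal V$, define the seminorms

$$\mathcal D_\delta(g)=\sup\Big|\int\big(D_fF-F\langle B_\delta,f\rangle\big)g\,d\mu\Big|,\qquad|\mathcal V|_*=\sup\|\langle\mathcal V,f\rangle\|_2 .$$

The suprema are over $\|F\|_2+\|\nabla F\|_2\le1$ and $|f|_3\le1$. By (5.1), and by (1.2) applied to $Fg$,

$$\mathcal D_\delta(g)\lesssim b_\delta^{1/2}\|g\|_4, \tag{5.3}$$

$$\mathcal D_\delta(g)\le|\nabla g|_*+C\delta^\theta\big(\|g\|_\infty+\|\nabla g\|_\infty\big)\qquad\text{for }g\in\mathcal A. \tag{5.4}$$

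**Lemma 5.1.** *Let $\mathcal V$ be a finite sum of terms $Gh$, with $G\in\mathrm{Cyl}^b$ and $h\in C_c^\infty(\Lambda)$. There are $u^\eta\in\mathcal A$, $0<\eta\le1$, such that $\sup_{\eta,\delta}\mathcal D_\delta(u^\eta)<\infty$ and, as $\eta\to0$,*

$$\|u^\eta\|_\infty\to0,\qquad|\nabla u^\eta-\mathcal V|_*\to0 .$$

**Proof.** We may take $\mathcal V=Gh$. Put

$$y=\frac{\langle B_\eta,h\rangle}{9\lambda^2b_\eta},\qquad z=\eta^3\langle\varphi_\eta^4,h^2\rangle,\qquad s=b_\eta^{-1/4}.$$

Approximation by Riemann sums shows that $y,z\in\mathbb D$. We compute

$$D_fy=\langle f_\eta,h\rangle+\frac{\langle f,Ah\rangle+\langle3\lambda(\varphi_\eta^2-a_\eta)+r,\,f_\eta h\rangle}{9\lambda^2b_\eta}.$$

By (5.1), $\|y\|_p\lesssim b_\eta^{-1/2}$ and $\|D_fy-\langle f,h\rangle\|_p\lesssim b_\eta^{-1}|f|_3$. By (1.1), $\|z\|_p\lesssim\eta^{1/2}$, so $\mu(z>1)=O(\eta^n)$ for every $n$.

Let $\zeta$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set

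$$u^\eta=G\,\zeta(z)\,s\tanh(y/s).$$

Then $\|u^\eta\|_\infty\lesssim s$ and $\|u^\eta\|_4\lesssim b_\eta^{-1/2}$. On $\{z\le2\}$ we have

$$\|\nabla y\|_{L^2}\lesssim\eta^{-1}+\|\varphi_\eta^2h\|_{L^2}\lesssim\eta^{-3/2},\qquad\|\nabla z\|_{L^2}\lesssim\eta^{3/2}\|\varphi_\eta^3h^2\|_{L^1}\lesssim\eta^{-3/4}.$$

Hence $u^\eta\in\mathcal A$ and $\|\nabla u^\eta\|_\infty\lesssim\eta^{-3/2}$.

In $\nabla u^\eta$, the term containing $\nabla G$ is $O(s)$, and the term containing $\zeta'$ is supported on $\{z>1\}$. Both tend to zero in $|\cdot|_*$. The remaining term is $G\zeta(z)\tanh'(y/s)\nabla y$. It tends to $Gh$ in $|\cdot|_*$, because $y/s\to0$ in probability.

Finally, for $\delta\ge\eta^6$ we have $b_\delta\lesssim b_\eta$, and (5.3) bounds $\mathcal D_\delta(u^\eta)$. For $\delta<\eta^6$ we have $\delta^\theta\eta^{-3/2}\le1$, and we use (5.4). □

The bound on $\mathcal D_\delta(u^\eta)$ is not controlled by $|\mathcal V|_*$. Averaging over widely separated scales repairs this.

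**Lemma 5.2.** *For $g\in\mathcal A$ and $\alpha>0$ there is $u\in\mathcal A$ with*

$$\|u\|_\infty\le\alpha,\qquad|\nabla(g+u)|_*\le2\alpha,\qquad\sup_\delta\mathcal D_\delta(u)\le|\nabla g|_*+4\alpha .$$

**Proof.** The fields in Lemma 5.1 are dense in $L^2(\mu;L^2(\Lambda))$. Choose one with $|\mathcal V+\nabla g|_*\le\alpha$, and choose an integer $n\ge\alpha^{-1}\sup_{\eta,\delta}\mathcal D_\delta(u^\eta)$.

Set $\delta_0=1$. Given $\delta_{i-1}$, use Lemma 5.1 and (5.3) to choose $u_i=u^{\eta_i}$ with

$$\|u_i\|_\infty\le\alpha,\qquad|\nabla u_i-\mathcal V|_*\le\alpha,\qquad\mathcal D_\delta(u_i)\le\alpha\ \text{ for }\delta\ge\delta_{i-1}.$$

Then use (5.4) to choose $\delta_i<\delta_{i-1}$ such that $\mathcal D_\delta(u_i)\le|\nabla g|_*+3\alpha$ for $\delta\le\delta_i$.

Let $u=n^{-1}\sum_{i=1}^nu_i$. Each $\delta$ lies in at most one interval $(\delta_i,\delta_{i-1})$, and the corresponding term contributes at most $\alpha$ to $\mathcal D_\delta(u)$. The three bounds follow. □

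**Proof of Theorem 1.3.** Let $g_0\in\mathrm{Cyl}^b$ be a probability density with $\inf g_0>0$. Such functions are dense in $L^1(\mu)$ among all probability densities. Fix a small $\alpha>0$. Define $g_{n+1}=g_n+u_n$, where $u_n$ is given by Lemma 5.2 for $g_n$ and $2^{-n}\alpha$.

Then $g_n$ converges in $L^\infty(\mu)$ to some $g$ with $\|g-g_0\|_\infty\le2\alpha$. By (5.3), $\mathcal D_\delta$ is continuous on $L^\infty(\mu)$ for fixed $\delta$. Using (5.4) for $g_n$, we obtain for every $n\ge1$

$$\limsup_{\delta\to0}\mathcal D_\delta(g)\le|\nabla g_n|_*+\sum_{m\ge n}\big(|\nabla g_m|_*+2^{2-m}\alpha\big)\lesssim2^{-n}\alpha .$$

Hence $\mathcal D_\delta(g)\to0$. If $2\alpha<\inf g_0$, the normalization $\nu$ of $g\mu$ has density bounded above and away from zero. It is therefore regular and satisfies (1.3). Its distance from $g_0\mu$ in total variation is $O(\alpha)$. □

# Appendix A. Besov spaces of random fields

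Let $1/p=\sum_i1/p_i\le1$. We have

$$\|u\prec v\|_{\beta+(\alpha\wedge0),p}\lesssim\|u\|_{\alpha,p_1}\|v\|_{\beta,p_2}\ \ (\alpha\ne0),\qquad\|u\circ v\|_{\alpha+\beta,p}\lesssim\|u\|_{\alpha,p_1}\|v\|_{\beta,p_2}\ \ (\alpha+\beta>0). \tag{A.1}$$

The first bound holds for $\alpha=0$ with $\sup_{t,x}\|u(t,x)\|_{p_1}$ in place of $\|u\|_{0,p_1}$. If $0<\alpha<1$ and $\beta+\gamma<0<\alpha+\beta+\gamma$, then

$$\|\mathrm{com}(u,v,w)\|_{\alpha+\beta+\gamma,p}\lesssim\|u\|_{\alpha,p_1}\|v\|_{\beta,p_2}\|w\|_{\gamma,p_3}. \tag{A.2}$$

If instead $(\alpha,1/p)=s(\alpha_1,1/p_1)+(1-s)(\alpha_2,1/p_2)$ with $0\le s\le1$, then

$$\|u\|_{\alpha,p}\le\|u\|_{\alpha_1,p_1}^s\|u\|_{\alpha_2,p_2}^{1-s}. \tag{A.3}$$

The mollifier and the heat operator satisfy

$$\|u_\delta\|_{\alpha+\gamma,p}\lesssim\delta^{-\gamma}\|u\|_{\alpha,p}\ \ (\gamma\ge0),\qquad\|u_\delta-u\|_{\alpha-\gamma,p}\lesssim\delta^\gamma\|u\|_{\alpha,p}\ \ (0\le\gamma\le1), \tag{A.4}$$

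$$\|Iu\|_{\alpha,p}\lesssim\|u\|_{\alpha-2,p}\ \ (\alpha\in\mathbb R),\qquad[Iu]_{\alpha,p}\lesssim\|u\|_{\alpha-2,p}\ \ (0<\alpha<2). \tag{A.5}$$

For deterministic functions these estimates are standard [BCD11, GIP15]. Their proofs use only Fourier supports, convolution with integrable kernels and pointwise products. They therefore apply to $L^p$-valued functions, by the inequalities of Minkowski and Hölder.

For $0<\alpha<1$ and $1/p=1/p_1+1/p_2$ we also have

$$\|I(u\prec v)-u\prec Iv\|_{\alpha+\beta+2,p}\lesssim\big(\|u\|_{\alpha,p_1}+[u]_{\alpha,p_1}\big)\|v\|_{\beta,p_2}. \tag{A.6}$$

Indeed, with $u_j=\sum_{i<j-1}\Delta_iu$, the $j$-th term of the difference is

$$\int_{-\infty}^t\!\int k_{j,t-s}(x-y)\big(u_j(s,y)-u_j(t,x)\big)\Delta_jv(s,y)\,dy\,ds .$$

Here $k_{j,\tau}$ is the heat kernel localized to an annulus of size $2^j$. It satisfies $\int|k_{j,\tau}(y)|(|y|+\tau^{1/2})^\alpha dy\lesssim2^{-j\alpha}e^{-c4^j\tau}$, which gives (A.6).

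Finally, let $\zeta$ be a cutoff with bounded derivatives, supported in a ball of radius $L\ge1$. Duality and Besov embedding give, for $k+\alpha>0$ and for $p>3/\kappa$ respectively,

$$\|\langle u_t,f\rangle\|_p\lesssim\|u\|_{\alpha,p}|f|_k,\qquad\mathbb E\|\zeta u_t\|_{C^{\alpha-\kappa}}^p\lesssim L^3\|u\|_{\alpha,p}^p. \tag{A.7}$$

# Appendix B. Stochastic estimates

We prove Proposition 2.2 by the Fourier method of [CC18, MWX17], keeping track of both cutoffs. On a torus, integrals over momenta denote Riemann sums.

All the fields are stationary and belong to finitely many Wiener chaoses. By hypercontractivity, a spectral density bounded by $\langle k\rangle^{-3-2\alpha}$ gives a bound in $\mathcal C^\alpha_p$. The mode $\hat X(t,k)$ has time covariance $\langle k\rangle^{-2}e^{-|t-s|\langle k\rangle^2}$. We use the elementary estimate

$$\int\langle k_1\rangle^{-\alpha}\langle k-k_1\rangle^{-\beta}(\langle k_1\rangle+\langle k\rangle)^{-\gamma}dk_1\lesssim\langle k\rangle^{3-\alpha-\beta-\gamma},\qquad\alpha,\beta<3<\alpha+\beta+\gamma. \tag{B.1}$$

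The mollifiers multiply each chaos kernel by a factor of modulus at most one. This factor differs from one by $O((\varepsilon+\delta)^\theta K^\theta)$, where $K$ is the sum of $\langle k_i\rangle$ over all the factors $X$. Except for the renormalized terms, it thus suffices to bound the unmollified kernels in absolute value, with an extra factor $K^\theta$.

*Wick powers.* The densities of $X$, $Q$ and $H$ are bounded by $\langle k\rangle^{2\theta-2}$, $\langle k\rangle^{2\theta-1}$ and $\langle k\rangle^{2\theta-5}$. The covariance of the $k$-th mode of ${:}X^3{:}$, integrated over the time lag, is bounded by

$$\int_{k_1+k_2+k_3=k}K^{2\theta-2}\prod_i\langle k_i\rangle^{-2}\lesssim\langle k\rangle^{2\theta-2}.$$

So the time integral of this mode against a weight $w$ has variance $\lesssim\|w\|_{L^2}^2\langle k\rangle^{2\theta-2}$. This gives the density $\langle k\rangle^{2\theta-4}$ for $T$ and for $I({:}X^3{:})$. It also gives iii, since $|\hat f(k)|\lesssim\langle k\rangle^{-1}|f|_1$ and $\theta<1/2$.

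For $0<t-s\le1$, the increment $T_t-T_s=\int_s^t({:}X^3{:}-AT)$ has density $\lesssim\min((t-s)\langle k\rangle^{-2},\langle k\rangle^{-4})$. Hence $[T]_{1/2,p}\lesssim1$. The bound on $Q$ in ii follows by interpolating i with the bound $\|Q\|_{n,p}\lesssim\varepsilon^{-n-1}$, for $n$ large.

*Resonant products with no contraction.* The two momenta are comparable. By (B.1), the densities for $\Theta_1$, $\Theta_2$, $\Theta_3$ are bounded by

$$\langle k\rangle^{2\theta-3},\qquad\langle k\rangle^{2\theta-3},\qquad\langle k\rangle^{2\theta-2}. \tag{B.2}$$

*One contraction.* Let $q$ be the contracted momentum, and let $k'$ be the total free momentum of the factor under $I$. Resonance forces $\langle q+k'\rangle\gtrsim\langle k\rangle$. Integrating in time and in $q$ produces the weight

$$\int\langle q\rangle^{\theta-2}(\langle q\rangle+\langle k'\rangle+\langle k\rangle)^{-2}dq\lesssim(\langle k'\rangle+\langle k\rangle)^{\theta-1}.$$

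If $K^\theta$ falls on a free factor instead, the densities of $X$ and $Q$ lead to the same result. For $\Theta_1$ we get the density $\langle k\rangle^{-1}\langle k\rangle^{2\theta-2}$. For $\Theta_2$ and $\Theta_3$ we apply (B.1) with exponents $(2,2,2-2\theta)$ and $(2,1,2-2\theta)$. This gives (B.2) again.

*Two contractions.* In $Q\circ H$ this term is exactly $b$. In $Q\circ T$, let $q_1,q_2$ be the contracted momenta, and put $q=q_1+q_2$ and $M=\langle q_1\rangle+\langle q_2\rangle$. Let $\varpi(q,k)$ be $\hat\rho(\delta(q+k))$ times the symbol of the resonant product at $(-q,q+k)$. Then $\varpi(q,0)=\hat\rho(\delta q)$ and $|\varpi(q,k)-\varpi(q,0)|\lesssim1\wedge(|k|/\langle q\rangle)$.

Subtract $3bX_\varepsilon$. The $k$-th mode of the difference is the integral over $q_1,q_2$ of $6\langle q_1\rangle^{-2}\langle q_2\rangle^{-2}$, times mollifiers, times

$$\int_0^\infty e^{-u(\langle q_1\rangle^2+\langle q_2\rangle^2)}\Big[e^{-u\langle q+k\rangle^2}\varpi(q,k)\hat X(t-u,k)-e^{-u\langle q\rangle^2}\varpi(q,0)\hat X(t,k)\Big]du .$$

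The increment of $\hat X$ has standard deviation $\lesssim u^{1/2}$. Hence this expression has standard deviation $\lesssim\langle k\rangle^{-1}M^{-2}(1\wedge\langle k\rangle/\langle q\rangle)$. Removing the mollifiers changes it by at most a constant times $\langle k\rangle^{-1}M^{-2}(\varepsilon+\delta)(M+\langle k\rangle)$.

Take the geometric mean of these two bounds, with weights $1-\theta$ and $\theta$, and integrate. Since $\theta<1/2$, the result is at most a constant times

$$(\varepsilon+\delta)^\theta\langle k\rangle^{-1}\int\frac{(\langle q\rangle+\langle k\rangle)^\theta}{\langle q\rangle^3}\Big(1\wedge\frac{\langle k\rangle}{\langle q\rangle}\Big)^{1-\theta}dq\lesssim(\varepsilon+\delta)^\theta\langle k\rangle^{\theta-1+\kappa}.$$

What is left of $\Theta_3$ is $3b(X_\varepsilon-S_\delta X_\varepsilon)$. It vanishes for $\delta=0$. Otherwise $b\lesssim\log(e/\delta)$, as shown below, and (A.4) applies. This proves i.

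*The field $|\nabla H|^2-b$.* Only $\nabla H\circ\nabla H$ needs attention. Its terms with zero and one contraction obey the same bounds as for $\Theta_2$. For the latter we use that, if both heat kernels carry momenta of size $N$,

$$N^2\int_0^\infty\!\!\int_0^\infty e^{-cN^2(u+u')-|u-u'|\langle q\rangle^2}du\,du'\lesssim(N+\langle q\rangle)^{-2}.$$

By stationarity the mean is $\mathbb E|\nabla H|^2=b-\mathbb EH^2$, and $\mathbb EH^2\lesssim1$. This completes ii.

*The constants.* On $\mathbb R^3$ we have $\mathcal G_t\le\mathcal G_0=\int_0^\infty P_t\,dt=e^{-|x|}/(4\pi|x|)$ and $S_\delta\mathcal G_0\lesssim e^{-|x|}/(|x|+\delta)$. Further mollification preserves the last bound. This gives $b\lesssim\log(e/\delta)$, and it bounds the variance of $\langle{:}X_\delta^3{:},f\rangle$ by a constant times $\log(e/\delta)\|f\|_{L^2}^2$.

For the lower bound on $b_\delta$, integrate over $\delta^2\le t\le2$ and $|x|\le t^{1/2}$. There $S_\delta P_t\gtrsim t^{-3/2}$ and $S_\delta\mathcal G_t\gtrsim t^{-1/2}$.

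The kernels on the torus are the periodizations of those on $\mathbb R^3$. Hence the two values of $b$ differ by at most a constant times

$$\sum_{(n,m)\ne(0,0)}\int_{\mathbb R^3}\mathcal G_0(x)\,\mathcal G_0(x+n\ell)\,\mathcal G_0(x+m\ell)\,dx\lesssim e^{-\ell/2}.$$

The two values of $a$ differ by at most a constant times $\sum_{n\ne0}\mathcal G_0(n\ell)$. This proves iv. □

# Appendix C. Estimates for the difference of two solutions

Fix $\varepsilon>0$ and the index $(\varepsilon,0)$. Let $\tilde\varphi=X+\tilde Z$ be smooth in space and solve (3.3). Put

$$q_0=9\lambda^2(|\nabla H|^2-b)-r-6\lambda X\tilde Z-3\lambda\tilde Z^2 .$$

Let $0\le\zeta_L\le1$ be cutoffs with uniformly bounded derivatives, equal to $1$ on $\mathsf B_L$ and supported in $\mathsf B_{L+1}$. Write $\|u\|_{(\alpha)}=\|\zeta_{L+4}u\|_{C^\alpha}$. For $s\le t$ define

$$K_*=2+\sup_{0\le s'\le t}\|H_{s'}\|_{(15/16)},\qquad K_s=K_*+\|Q_s\|_{(-2)}+\|\tilde\varphi_s\|_{(-3/4)}+\|q_0(s)\|_{(-3/4)} .$$

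In both our applications, $\tilde Z+\lambda T$ is bounded in $\mathcal C^{1-}$. By (5.2) and Proposition 2.2 ii, $q_0$ is then bounded in $\mathcal C^{-1/2-}$. By (A.7), and Kolmogorov's criterion for $H$, we have $\mathbb EK_s^p\lesssim L^4$ for $t\le L$ and all large $p$. Hölder's inequality then gives, uniformly in $\varepsilon$,

$$\mathbb EK_s^p\lesssim L^\kappa\qquad\text{for all }p<\infty. \tag{C.1}$$

Below, $c$ denotes a numerical exponent that may change from line to line.

**Lemma C.1.** *If $\psi$ is smooth in space and satisfies (3.4), then*

$$\int_{\mathsf B_L}e^{-\langle x\rangle}(\psi_t-\tilde\varphi_t)^2dx\le C\exp\Big(C\int_0^tK_s^c\,ds\Big)\int_0^tK_s^c\big(e^{-L/2}+\|E_s\|_{(-3/4)}^2\big)ds .$$

**Proof.** *Step 1: the exponential transform.* Let $\eta=K_*^{-2}$ and $h=3\lambda(1-S_\eta)(\zeta_{L+4}H)$. Then $|h|\lesssim1$ and $\|h\|_{C^{15/16}}\lesssim K_*$. On $\mathsf B_{L+3}$ we have $\mathcal Lh=3\lambda(Q-Q_\eta)$. Hence $v=e^h(\psi-\tilde\varphi)$ solves, on $\mathsf B_{L+2}$,

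$$\mathcal Lv=-2\nabla h\cdot\nabla v+qv-3\lambda\tilde\varphi e^{-h}v^2-\lambda e^{-2h}v^3-e^h(E+d\tilde\varphi), \tag{C.2}$$

where

$$q=q_0-d-h-3\lambda Q_\eta+9\lambda^2\big(|\nabla H_\eta|^2-2\nabla H\cdot\nabla H_\eta\big).$$

We have $\|\zeta_{L+1}q\|_{C^{-3/4}}\lesssim K_s^c$.

*Step 2: a corrector for the drift.* The drift $\nabla h$ is too rough for a direct energy estimate. We therefore solve

$$\partial_s\omega+\Delta\omega+2\,\mathrm{div}(\omega\nabla h)=m(\omega-1),\qquad\omega_t=1,$$

or equivalently $\omega_s=1+2\int_s^te^{(s'-s)(\Delta-m)}\mathrm{div}(\omega\nabla h)_{s'}\,ds'$. On $L^\infty([0,t];C^{7/8})$ the integral operator has norm $\lesssim K_*m^{-1/32}$. For $m=CK_*^{32}$ we obtain a solution with $1/2\le\omega\le2$ and $\|\omega\|_{C^{7/8}}\lesssim1$. It is classical, since $h$ is smooth in space.

*Step 3: the energy estimate.* Let $\sigma=\zeta_L^4e^{-\langle x\rangle}$ and $\mathsf e(s)=\int\sigma\omega v^2$. Integration by parts gives

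$$\mathsf e'+2\int\sigma\omega\big(|\nabla v|^2+\lambda e^{-2h}v^4\big)=\int\big(\omega\Delta\sigma+\sigma g_1+\nabla\sigma\cdot g_2\big)v^2+\int\sigma\big(g_3v^3+g_4v\big),$$

where

$$g_1=m(\omega-1)+2\omega(q-1),\qquad g_2=2(\nabla\omega+\omega\nabla h),$$

$$g_3=-6\lambda\omega e^{-h}\tilde\varphi,\qquad g_4=-2\omega e^h(E+d\tilde\varphi).$$

We may multiply each $g_i$ by $\zeta_{L+1}$. Then $g_1,g_2,g_3$ are $O(K_s^c)$ in $C^{-3/4}$, and $\|g_4\|_{C^{-3/4}}\lesssim K_s^c(\|E_s\|_{(-3/4)}+e^{-L})$.

Splitting at a frequency $N\ge1$, we can write any $g\in C^{-3/4}$ as $g^0+\mathrm{div}\,g^1$, with

$$\|g^0\|_{L^\infty}\lesssim N^{3/4}\|g\|_{C^{-3/4}},\qquad\|g^1\|_{L^\infty}\lesssim N^{-1/4}\|g\|_{C^{-3/4}} .$$

Take $N=1$ for $g_4$. For the other three take $N=CK_s^c$, so that $g^1$ is as small as we like. Integrate the divergences by parts. For example,

$$\Big|\int\sigma g_3v^3\Big|\le\int|g_3^0|\,\sigma|v|^3+\int|g_3^1|\big(|\nabla\sigma||v|^3+3\sigma v^2|\nabla v|\big).$$

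Young's inequality now gives, for some $c_0>0$,

$$\mathsf e'+c_0\int\sigma v^4\le CK_s^c\int\bar\sigma v^2+C\|g_4\|_{C^{-3/4}}^2,\qquad\bar\sigma=\sigma+|\nabla^2\sigma|+\frac{|\nabla\sigma|^2}{\sigma}.$$

Here $\bar\sigma\lesssim\sigma+\zeta_L^2e^{-\langle x\rangle}\mathbf 1_{|x|>L}$. The contribution of the second part is at most $c_0\int\sigma v^4+CK_s^{2c}e^{-L/2}$. Therefore

$$\mathsf e'\lesssim K_s^c\big(\mathsf e+e^{-L/2}+\|E_s\|_{(-3/4)}^2\big),\qquad\mathsf e(0)=0,$$

and Gronwall's lemma concludes the proof. □

**Proof of Proposition 3.2.** We apply a large constant force for a short time. Let $\tilde\varphi=\psi^\varepsilon$ be the stationary solution of Section 4.1. Let $\tau=\ell^{-n}$ and $M=\ell^2/\tau$, with $n$ to be chosen. Let $\psi$ solve (2.9) on $[0,\tau]$ with $M$ added to the right side, and with $\psi_0=\tilde\varphi_0$.

Take $L=\ell$, $t=1$ and $h=3\lambda(1-S_\eta)H$. Then $v=e^h(\psi-\tilde\varphi)$ solves (C.2) on the torus, with $d=0$ and $E=-M$. Fix a large $p$. By Lemma 4.1, (A.7) and (C.1), the event

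$$\|K\|_{L^p(0,1)}\le\ell,\qquad\|\tilde Z_\tau\|_{L^\infty}\le\ell$$

has probability tending to one as $\ell\to\infty$, uniformly in $\varepsilon$. We work on this event.

Let $v^0_s=M\int_0^se^{-(s-s')A}e^{h_{s'}}ds'$ and

$$\mathcal N(v)=\sup_{s\le\tau}\big(\|v_s\|_{C^{7/8}}+\tau^{1/8}\|v_s\|_{C^{9/8}}\big).$$

Then $\mathcal N(v^0)\lesssim\ell^3$. Also $v_\tau^0\gtrsim\ell^2$ everywhere, since $|h|\lesssim1$.

In (C.2), the drift term is $O(K_*\|v\|_{C^{9/8}})$ in $C^{-1/16}$. The next three terms are $O(K_s^c(1+\|v\|_{C^{7/8}})^3)$ in $C^{-3/4}$. The heat kernel bounds and Hölder's inequality in time give

$$\mathcal N(v-v^0)\lesssim\tau^{1/8}\ell^c(1+\mathcal N(v))^3,$$

and the same bound holds on every shorter interval $[0,s]$. For a large fixed $n$, a continuity argument yields $\|v_\tau-v_\tau^0\|_{L^\infty}\lesssim1$. Hence, for large $\ell$,

$$\psi_\tau-X_\tau=\tilde Z_\tau+e^{-h}v_\tau\ge\ell .$$

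Let $\varepsilon\to0$ along the subsequence of Section 4.1. The force is a Cameron–Martin shift of $\xi$, so Theorem 2.5 i still applies. Thus $(X_\tau,\psi_\tau)$ converges in law to a pair consisting of a free field and a field $\psi^+$. The event above is closed, so the lower bound on its probability passes to the limit.

The field $\psi^+$ is obtained by running $\Phi$ from $\mu_\ell$ with the shifted noise, and without the shift its law would be $\mu_\ell$. The Cameron–Martin formula and the monotonicity of relative entropy under measurable maps give

$$\mathrm{Ent}(\mathrm{Law}\,\psi^+\,|\,\mu_\ell)\le\tfrac14M^2\tau\ell^3\le\ell^{n+7}.\qquad\square$$
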